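\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Can}{\mathrm{Can}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Isoperimetry for free Burnside groups]{Asymptotically sharp isoperimetry for free Burnside groups}
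\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $m\ge2$ and odd $n\ge413$, we determine the isoperimetric constant of the free Burnside group $B(m,n)$ up to an error of order $n^{-2}$: it lies between $m-1-1/(n-124)$ and $m-1-1/(n-3/2)$. For two generators, this raises the constant $\frac25(1-4/n)$ of Cascioli, Shepherd and Tent to $1-1/(n-124)$. We also obtain the lower bound $m-1-10/n$, and hence nonamenability, for every $n\ge8000$, even or odd. In both ranges the Tarski number of $B(m,n)$ is exactly $6$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Burnside's question of 1902 on finitely generated torsion groups \cite{Burnside} leads, when the exponent is bounded, to the free Burnside groups
\[
  B(m,n)=F_m/\ncl{w^n\mid w\in F_m},\qquad m\ge2.
\]
Novikov and Adian \cite{NA} showed that these groups are infinite for odd $n\ge4381$, and Adian \cite{Adian79} reached $n\ge665$. Atkarskaya, Rips and Tent \cite{ART} obtained $n\ge557$ by constructing canonical forms. Recent preprints refine their construction to give $491$ \cite{JR}, $449$ \cite{MMS} and $413$ \cite{MM}, and the bound $377$ has been announced \cite{MM3}. Even exponents were treated by Ivanov \cite{Ivanov} and Lysenok \cite{Lysenok}; by the latter work, $B(m,n)$ is infinite for all $n\ge8000$.

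Nonamenability was first established by Adian \cite{Adian83}, for odd $n\ge665$. Osin \cite{Osin} and Atabekyan \cite{Atabekyan} proved uniform nonamenability for larger odd exponents, and Akhmedov \cite{Akhmedov} derived nonamenability from the fact that aperiodic words represent distinct elements. For odd $n\ge557$, Cascioli, Shepherd and Tent \cite{CST} showed that two distinct standard generators $a,b$ satisfy
\begin{equation}\label{eq:CST}
  |aF\setminus F|+|bF\setminus F|\ge\frac25\left(1-\frac4n\right)|F|
\end{equation}
for all finite $F\subseteq B(m,n)$. Cascioli \cite[Remark~3.6]{Cascioli} obtained the constant $\frac12$ with a specially constructed pair of elements in place of $a,b$.

We study the best constant in such inequalities. Let $a_1,\dots,a_m$ be the standard generators, and put
\[
  h(m,n)=\inf_F\frac1{|F|}\sum_{i=1}^m|a_iF\setminus F|,
\]
where $F$ ranges over the nonempty finite subsets of $B(m,n)$. The analogous constant is $m-1$ for $F_m$, and $m-1-1/(n-1)$ for the free product of $m$ cyclic groups of order $n$.

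\begin{maintheorem}\label{thm:odd}
Let $m\ge2$ and let $n\ge413$ be odd. Then
\begin{equation}\label{eq:main}
  m-1-\frac1{n-124}\ \le\ h(m,n)\ <\ m-1-\frac1{n-3/2}.
\end{equation}
Moreover, for any two distinct standard generators $a,b$ and every finite $F\subseteq B(m,n)$,
\begin{equation}\label{eq:two}
  |aF\setminus F|+|bF\setminus F|\ge\left(1-\frac1{n-124}\right)|F|.
\end{equation}
\end{maintheorem}

Thus $h(m,n)=m-1-1/n+O(n^{-2})$ for odd $n$, uniformly in $m$. The value for the free product is not attained, and the difference has order exactly $n^{-2}$. At $n=557$, inequality \eqref{eq:CST} gives $h(2,n)\ge0.397$, whereas \eqref{eq:main} gives $0.9976<h(2,n)<0.9982$.

The numbers $413$ and $124$ come from the canonical forms of Matveeva and Miasnikov \cite{MM}, to whom the wider range of odd exponents is due. Using only \cite{ART}, our proof gives Theorem~\ref{thm:odd} for odd $n\ge557$, with $164$ in place of $124$. In general, canonical forms with nesting constant $\tau$ give $10\tau+14$ in place of $124$. We do not rely on \cite{MM3}; if the properties listed in Section~\ref{sec:canonical} hold with $\tau=10$ for odd $n\ge377$, then the theorem extends to that range, with $114$.

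The method also applies to even exponents.

\begin{maintheorem}\label{thm:all}
Let $m\ge2$ and let $n\ge8000$ be any integer. Then
\[
  m-1-\frac{10}n\ \le\ h(m,n)\ <\ m-1-\frac1{n-3/2}.
\]
In particular, $B(m,n)$ is nonamenable.
\end{maintheorem}

We know of no earlier proof of nonamenability for exponents without a large odd divisor, such as $n=2^{13}$. The two theorems also control two other measures of nonamenability.

\begin{maincorollary}\label{cor:main}
Put $\varepsilon=1/(n-124)$ under the hypotheses of Theorem~\ref{thm:odd}, and $\varepsilon=10/n$ under those of Theorem~\ref{thm:all}. In either case the Tarski number of $B(m,n)$ is $6$, and the spectral radius $\varrho$ of the simple random walk satisfies
\[
  \frac{\sqrt{2m-1}}m\le\varrho\le\sqrt{1+\varepsilon}\;\frac{\sqrt{2m-1}}m.
\]
\end{maincorollary}

For odd $n\ge665$, the Tarski number was known to lie between $6$ and $14$ \cite{CGH}. Our deduction of the value $6$ is modelled on Ershov, Golan and Sapir \cite{EGS}. For odd $n\ge557$, this value can also be extracted from the counting argument of \cite{Cascioli}, applied to four elements.

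We do not determine $h(m,n)$ exactly. We expect that for odd $n$ the upper bound in \eqref{eq:main} has the correct term of order $n^{-2}$, but we have not proved this. Nor do we decide whether every infinite free Burnside group is nonamenable.

\subsection{Proof strategy}

The lower bounds say that a finite set $F$ spans barely more than $|F|$ edges of the Cayley graph. We divide these edges into segments, each contained in a coset of some $\langle a_i\rangle$. Starting from one point, we follow all chains of segments, and stop a chain as soon as its list of steps ends in a $p$-th power. For odd exponents, $p$ is slightly less than $n/2$. The chains then spell canonical words, so they have distinct endpoints and form a tree. The use of chains through cosets, and of canonical words containing long powers of a generator, comes from \cite{CST}.

The arguments of \cite{CST,Cascioli} use chains to find one or two cosets with few connections, and delete them. We delete the whole tree instead. It is attached to the remaining segments only at the ends of stopped chains, and the main point is that these are rare. In each period of the final power of a stopped chain, we find two positions from which the rest of that chain can be reconstructed. Consequently there are at least $2(p-3)$ segments for each stopped chain, and $2(p-3)$ differs from $n$ by a constant.

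The idea of charging a repetition to distinguished positions in its periods is taken from the proof of the runs theorem \cite{Runs} and its version for tries \cite{Tries}. Those papers use Lyndon words. We use positions at which no shorter cube ends, in the spirit of \cite{MRS}, because we need two positions per period.

Section~\ref{sec:preliminaries} states the results on Burnside groups that we use. Section~\ref{sec:chains} constructs the tree of chains, and Section~\ref{sec:counting} counts the stopped chains. The lower bounds, the upper bound and Corollary~\ref{cor:main} are proved in Section~\ref{sec:boundary}.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Amenability and edge density}

By F\o lner's criterion \cite{Folner}, $B(m,n)$ is nonamenable if and only if $h(m,n)>0$. Throughout, $m\ge2$ and $n\ge3$. Put $A_i=\langle a_i\rangle$. Abelianizing to $(\Z/n\Z)^m$ shows that $|A_i|=n$ and that $A_i\cap A_j=\{1\}$ for $i\ne j$. We use the Cayley graph with edges $\{x,a_ix\}$, labelled by $a_i$. This graph is simple, and right translations preserve it.

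Let $e(F)$ be the number of edges with both endpoints in a finite set $F$. Then
\begin{equation}\label{eq:density}
  \sum_{i=1}^m|a_iF\setminus F|=m|F|-e(F),
  \qquad
  h(m,n)=m-\sup_F\frac{e(F)}{|F|}.
\end{equation}
The following fact is standard.

\begin{lemma}\label{lem:quotient}
If $d\ge3$ divides $n$, then $h(m,n)\ge h(m,d)$.
\end{lemma}

\begin{proof}
Let $\pi:B(m,n)\to B(m,d)$ be the quotient map and let $F\subseteq B(m,n)$ be finite. Put $f(y)=|F\cap\pi^{-1}(y)|$ and $E_j=\{y\mid f(y)\ge j\}$ for $j\ge1$. Then $|F|=\sum_j|E_j|$, and
\[
  e(F)\le\sum_{i,y}\min\{f(y),f(a_iy)\}=\sum_je(E_j)\le\bigl(m-h(m,d)\bigr)|F|.\qedhere
\]
\end{proof}

\subsection{Notation and canonical forms}\label{sec:canonical}

A \emph{list} is a finite sequence, and sublists are always contiguous. A \emph{$p$-th power} is a list $Q^p$ with $Q$ nonempty. A nonempty list is \emph{primitive} if it is not a $p$-th power for any $p\ge2$. We use the theorem of Fine and Wilf \cite{FW}: a list of length at least $q+r$ with periods $q$ and $r$ also has period $\gcd(q,r)$. A \emph{word} is a list of letters $a_i^{\pm1}$, and its \emph{blocks} are its maximal subwords consisting of one repeated letter.

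For odd $n$, the construction of canonical forms depends on a nesting constant $\tau$. It produces sets $\Can_1\supseteq\Can_2\supseteq\cdots$ of reduced words and sets $\Rel_r$ of relators. For $r\ge2$, each member of $\Rel_r$ has the form $c^n$, where $c$ is cyclically reduced and is not a power of a single letter. We need three properties.
\begin{enumerate}[label=(C\arabic*),leftmargin=*]
\item\label{C1} A reduced word whose blocks have length at most $(n-1)/2$ lies in $\Can_1$.
\item\label{C2} Let $r\ge2$ and $W\in\Can_{r-1}$. Suppose that, whenever $c^n\in\Rel_r$, every common subword of $W$ and a power of $c$ has length at most $(n/2-5\tau-2)|c|$. Then $W\in\Can_r$.
\item\label{C3} Distinct words in $\bigcap_r\Can_r$ represent distinct elements of $B(m,n)$.
\end{enumerate}
For $\tau=15$ and odd $n\ge557$, these are Section~5.2, IH~4 and Theorem~8.1 (with IH~6) of \cite{ART}. They are the properties used in \cite{CST}; see also \cite{MMS}, which repairs some steps in the proof of \cite{ART}. Matveeva and Miasnikov \cite[Sections~1.4 and~2]{MM} obtain the same statements for $\tau=11$ and odd $n\ge413$.

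For even exponents we use the following result.

\begin{theorem}[Lysenok \cite{Lysenok}]\label{thm:lysenok}
Let $n\ge8000$ be divisible by $16$. Every nonempty reduced word that represents the identity in $B(m,n)$ contains a nonempty subword of the form $V^{n/2-1240}$.
\end{theorem}

We need only the weaker conclusion that such a word contains an $(n/4)$-th power.

\subsection{A criterion for distinct products}

We treat two cases in parallel.

In the \emph{odd case}, $n$ is odd, properties \ref{C1}--\ref{C3} hold with nesting constant $\tau$, and $n\ge36\tau+17$. A \emph{step} is a nontrivial element of some $A_i$. A list of steps is \emph{reduced} if consecutive entries lie in different subgroups $A_i$. We put
\[
  p=\frac{n-7}2-5\tau,\qquad \kappa=2.
\]

In the \emph{even case}, $n\ge8000$ is divisible by $16$. A \emph{step} is a letter $a_i^{\pm1}$. A list of steps is \emph{reduced} if no two consecutive entries are mutually inverse. We put
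\[
  p=\frac n8-1,\qquad \kappa=1.
\]

In both cases let $L=\kappa(p-3)$. Explicitly,
\begin{equation}\label{eq:L}
  L=n-10\tau-13\quad\text{(odd case)},\qquad L=\frac n8-4\quad\text{(even case)},
\end{equation}
so that $2\le L\le n-1$.

\begin{definition}
A reduced list of steps is \emph{admissible} if none of its proper prefixes contains a $p$-th power. It is \emph{terminal} if it is admissible and contains a $p$-th power, which is then necessarily a suffix.
\end{definition}

\begin{lemma}\label{lem:distinct}
Distinct admissible lists $(s_1,\dots,s_t)$ have distinct products $s_t\cdots s_1$ in $B(m,n)$.
\end{lemma}

\begin{proof}
\emph{Odd case.} Write each step as $a_i^d$ with $0<|d|\le(n-1)/2$, and let $W$ be the resulting word for $s_t\cdots s_1$. It is reduced and its blocks are the steps, so it determines the list. By \ref{C3}, it suffices to prove that $W\in\Can_r$ for all $r$. Property \ref{C1} gives $W\in\Can_1$. We check the hypothesis of \ref{C2} for every $r\ge2$.

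Note that $n/2-5\tau-2=p+3/2$. Suppose that $c^n\in\Rel_r$, and that $W$ and a power of $c$ have a common subword $u$ with $|u|>(p+3/2)|c|$. In the cyclic word $c$, the letter changes at $q\ge2$ places. The word $u$ has at least $(p+1)|c|$ gaps between consecutive letters, so the letter changes at no fewer than $(p+1)q$ of them. These gaps enclose at least $(p+1)q-1\ge pq$ consecutive blocks of $W$, and the list of these blocks has period $q$. None of them is the first or last block of $W$. Hence $(s_1,\dots,s_{t-1})$ contains a $p$-th power, contrary to admissibility.

\emph{Even case.} Suppose that two distinct admissible lists give words $W,W'$ representing the same element. The free reduction of $W^{-1}W'$ is a nonempty word $W_0^{-1}W_0'$, where $W_0$ and $W_0'$ are suffixes of $W$ and $W'$. Since $n/4=2(p+1)$, Theorem~\ref{thm:lysenok} provides a subword $V^{2(p+1)}$ of this word. One half of that subword lies entirely in $W_0^{-1}$ or entirely in $W_0'$. Thus one of the two lists contains a $(p+1)$-th power. After deleting its last entry it still contains a $p$-th power, a contradiction.
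\end{proof}

\section{Admissible chains through segments}\label{sec:chains}

\subsection{Segments}

Fix a finite set $F\subseteq B(m,n)$. In the odd case, consider for each $i$ the graph on $F$ formed by the edges labelled $a_i$. A \emph{segment of type $i$} is the vertex set of a component of this graph with at least one edge. It spans either a path or a full $n$-cycle, and distinct segments of the same type are disjoint. In the even case, a \emph{segment} is simply an edge $\{x,a_ix\}\subseteq F$.

In both cases, two distinct points lie in at most one segment, and
\begin{equation}\label{eq:edge-sum}
  e(F)=\sum_Ce(C),
\end{equation}
where the sum runs over all segments of $F$.

\subsection{Chains and their lists}

Let $\cC$ be a nonempty family of segments of $F$, and fix $x_0\in\bigcup\cC$. A \emph{chain} is a sequence
\[
  \gamma=(x_0,C_1,x_1,\dots,C_t,x_t),\qquad t\ge0,
\]
in which $C_j\in\cC$, the points $x_{j-1},x_j$ are distinct and lie in $C_j$, and consecutive segments are distinct. Its \emph{list} is $(s_1,\dots,s_t)$, where $s_j=x_jx_{j-1}^{-1}$.

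This is a reduced list of steps. Indeed, in the odd case consecutive segments meet, so they have different types. In the even case, $s_{j+1}=s_j^{-1}$ would force $C_{j+1}=C_j$. The list determines the chain, and $x_t=s_t\cdots s_1x_0$.

We call a chain \emph{admissible} or \emph{terminal} if its list is. Lemma~\ref{lem:distinct} shows that
\begin{equation}\label{eq:endpoints}
  \text{distinct admissible chains have distinct endpoints.}
\end{equation}
In particular, there are finitely many admissible chains. Let $U$ be the set of their endpoints, let $T\subseteq U$ be the set of endpoints of terminal chains, and let $\cD\subseteq\cC$ be the family of segments occurring in admissible chains.

\begin{lemma}\label{lem:tree}
The family $\cD$ is nonempty, and the following hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item\label{it:size} $|U|=1+\sum_{C\in\cD}(|C|-1)$.
\item\label{it:closed} Every segment in $\cC$ that meets $U\setminus T$ belongs to $\cD$.
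\item\label{it:prefix} At most $|\cD|$ chains are proper initial parts of admissible chains.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $(\gamma,C)$ an \emph{entrance} if $\gamma$ is a nonterminal admissible chain, $C\in\cC$ contains its endpoint $x$, and $C$ is not the last segment of $\gamma$. An entrance gives $|C|-1$ admissible chains $(\gamma,C,y)$, one for each $y\in C\setminus\{x\}$. Every admissible chain with $t\ge1$ arises in this way exactly once. The chain $(x_0)$ belongs to an entrance, so $\cD\ne\varnothing$.

The map $(\gamma,C)\mapsto C$ sends the entrances onto $\cD$. We claim that it is injective. Suppose that $(\gamma,C)$ and $(\gamma',C)$ are entrances with $\gamma\ne\gamma'$. By \eqref{eq:endpoints}, the endpoints $x,x'$ of $\gamma,\gamma'$ differ. Then $(\gamma,C,x')$ and $\gamma'$ are admissible chains ending at $x'$. They are distinct, because only the first has $C$ as its last segment. This contradicts \eqref{eq:endpoints}.

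Counting the admissible chains by their last segment now proves \ref{it:size}. Every proper initial part of an admissible chain belongs to an entrance, which proves \ref{it:prefix}. Finally, suppose that $C\in\cC$ contains the endpoint of a nonterminal admissible chain $\gamma$. Then either $C$ is the last segment of $\gamma$, or $(\gamma,C)$ is an entrance. In both cases $C\in\cD$, which proves \ref{it:closed}.
\end{proof}

\section{Counting terminal chains}\label{sec:counting}

We next show that $T$ is small compared with $\cD$. The argument concerns only lists.

Let $z=(z_i)_{i\in\Z}$ be a periodic sequence with least period $q$. A position $i$ is \emph{clean} if no cube $Q^3$ with $|Q|<q$ ends at $i$. The set of clean positions is invariant under translation by $q$.

\begin{lemma}\label{lem:clean}
Among any $q$ consecutive positions, at least one is clean. If $z_i\ne z_{i+1}$ for all $i$, then at least two are clean.
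\end{lemma}

\begin{proof}
Put $k=2$ if $z_i\ne z_{i+1}$ for all $i$, and $k=1$ otherwise. We find $k$ clean positions that are distinct modulo $q$, by induction on $q$. If $z$ contains no cube $Q^3$ with $|Q|<q$, then all positions are clean, and $q\ge k$.

Otherwise, note that every cube $Q^3$ ends with the cube of a primitive list of length at most $|Q|$. Let $r<q$ be maximal such that $z$ contains $R^3$ for some primitive $R$ of length $r$. Since $z$ is periodic and $r$ is not one of its periods, the inequality $z_j\ne z_{j+r}$ holds for arbitrarily negative $j$. Slide the occurrence of $R^3$ to the left as far as possible, replacing $R$ by a cyclic shift at each move. We may then assume that
\begin{equation}\label{eq:left-end}
  R^3=(z_{j+1},\dots,z_{j+3r}),\qquad z_j\ne z_{j+r}.
\end{equation}

Let $z'$ be the $r$-periodic sequence that agrees with $z$ on $[j+1,j+3r]$. Its least period is $r$, and its consecutive entries are distinct if those of $z$ are. By induction, at least $k$ positions $i$ with
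\[
  j+2r\le i\le j+3r-1
\]
are clean for $z'$. They are distinct modulo $q$, since $r<q$. We claim that each of them is clean for $z$.

Suppose instead that a cube $Q^3$ with $|Q|<q$ ends at $i$ in $z$. We may take $Q$ primitive, so $|Q|\le r$ by maximality. If $|Q|=r$, then the cube covers both $j$ and $j+r$, contradicting \eqref{eq:left-end}. If $|Q|<r$, then the cube is not contained in $[j+1,i]$, because $i$ is clean for $z'$. It therefore covers $[j+1,j+2r]$, so $R^2$ has both periods $r$ and $|Q|$. By the Fine--Wilf theorem, $R^2$ has period $\gcd(r,|Q|)$, a proper divisor of $r$. This contradicts the primitivity of $R$.
\end{proof}

\begin{proposition}\label{prop:terminal}
In the notation of Section~\ref{sec:chains}, $L|T|\le|\cD|$.
\end{proposition}

\begin{proof}
Write the list of a terminal chain as $\sigma=YQ^p$, with $Q$ primitive of length $q$. Let $z$ be the $q$-periodic sequence with $(z_1,\dots,z_q)=Q$. In the odd case its consecutive entries are distinct, since $\sigma$ is reduced. By Lemma~\ref{lem:clean}, at least $\kappa(p-3)=L$ positions $i$ with $3q\le i<pq$ are clean. For each of them, assign to $\sigma$ the proper prefix
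\[
  \sigma_i=Y(z_1,\dots,z_i).
\]

The list $\sigma_i$ alone determines $\sigma$. Indeed, $\sigma_i$ ends with a cube of length $3q$. Any shorter cube at its end would lie within $(z_1,\dots,z_i)$, which is impossible because $i$ is clean. Hence $3q$ is the length of the shortest cube at the end of $\sigma_i$, and this determines $q$. We then recover $\sigma$ by continuing $\sigma_i$ with period $q$ until the list first contains a $p$-th power.

Thus different terminal chains are assigned disjoint sets of proper initial parts, each of size at least $L$. The result follows from Lemma~\ref{lem:tree}\ref{it:prefix}.
\end{proof}

\section{Boundary estimates and nonamenability}\label{sec:boundary}

\subsection{The lower bounds}

\begin{proposition}\label{prop:segments}
In both the odd and the even case, every family $\cC$ of segments of a finite set $F$ satisfies
\begin{equation}\label{eq:segments}
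  \sum_{C\in\cC}(|C|-1)\le\Bigl|\bigcup\cC\Bigr|+\frac{|\cC|}L.
\end{equation}
Consequently,
\begin{equation}\label{eq:edges}
  e(F)\le\left(1+\frac1{L-1}\right)|F|.
\end{equation}
\end{proposition}

\begin{proof}
We prove \eqref{eq:segments} by induction on $|\cC|$, the empty family being trivial. Choose $x_0\in\bigcup\cC$, define $U,T,\cD$ as in Section~\ref{sec:chains}, and put $\cC'=\cC\setminus\cD$. This is a smaller family. By Lemma~\ref{lem:tree}\ref{it:closed}, its union avoids $U\setminus T$, so
\[
  \Bigl|\bigcup\cC'\Bigr|+|U|\le\Bigl|\bigcup\cC\Bigr|+|T|.
\]
Lemma~\ref{lem:tree}\ref{it:size} and the induction hypothesis give
\[
  \sum_{C\in\cC}(|C|-1)
  \le\Bigl|\bigcup\cC'\Bigr|+\frac{|\cC'|}L+|U|
  \le\Bigl|\bigcup\cC\Bigr|+\frac{|\cC'|}L+|T|.
\]
Since $|T|\le|\cD|/L$ by Proposition~\ref{prop:terminal}, this proves \eqref{eq:segments}.

Next, every segment $C$ satisfies
\[
  \left(1-\frac1L\right)e(C)\le|C|-1-\frac1L.
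\]
For a path, this holds because $e(C)=|C|-1\ge1$. For an $n$-cycle, it is equivalent to $L\le n-1$. Summing over all segments and using \eqref{eq:edge-sum} and \eqref{eq:segments}, we obtain $(1-1/L)e(F)\le|F|$, which is \eqref{eq:edges}.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:odd} and~\ref{thm:all}]
In the odd case, $L-1=n-10\tau-14$ by \eqref{eq:L}. This equals $n-124$ for $\tau=11$ and $n-164$ for $\tau=15$. The lower bound in \eqref{eq:main} therefore follows from \eqref{eq:density} and \eqref{eq:edges}. Inequality \eqref{eq:two} follows as well, because
\begin{equation}\label{eq:pair}
  |aF\setminus F|+|bF\setminus F|\ge2|F|-e(F).
\end{equation}

Now let $n\ge8000$. If $16$ divides $n$, then the even case applies, with $L-1=n/8-5\ge n/10$. Otherwise $n$ has an odd divisor $d\ge n/8\ge1000$, and $d-164\ge n/8-164\ge n/10$. Lemma~\ref{lem:quotient} and the odd case with $\tau=15$ give
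\[
  h(m,n)\ge h(m,d)\ge m-1-\frac1{d-164}\ge m-1-\frac{10}n.\qedhere
\]
\end{proof}

\subsection{The upper bound}

Put $a=a_1$ and $b=a_2$. Under the hypotheses of either theorem, the lower bound and \eqref{eq:pair} show that no nonempty finite set is invariant under both $a$ and $b$. We first build one dense set from the relations $(ba)^n=(b^{-1}a)^n=1$, and then glue its translates together.

\begin{lemma}\label{lem:rings}
There is a finite set $K\subseteq\langle a,b\rangle$ with $|K|\ge2$ and
\[
  \frac{e(K)}{|K|-1}>\frac{2n-1}{2n-3}.
\]
\end{lemma}

\begin{proof}
Consider the incidence graph whose vertices are the elements of $\langle a,b\rangle$ and the right cosets of $A_1$ and $A_2$ in this subgroup, each element being joined to its two cosets. For $\delta=\pm1$ and $j\in\Z/n\Z$, put $u_j=(b^\delta a)^j$ and $v_j=au_j$. The sequence
\[
  \dots,\ u_j,\ A_1u_j,\ v_j,\ A_2v_j,\ u_{j+1},\ \dots
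\]
is a closed path in this graph. In $(\Z/n\Z)^2$, the images of $u_j$ and $v_j$ are $(j,\delta j)$ and $(j+1,\delta j)$. Hence the $2n$ elements are distinct, as are the $2n$ cosets, and the path is a cycle. The cycles for $\delta=1$ and $\delta=-1$ differ, because only the second contains an element with image $(1,-1)$. Both pass through the three cosets $A_2$, $A_1$ and $A_2a$.

Together the two cycles therefore involve $k\le4n-3$ cosets. Let $K$ be the union of these cosets, so that $e(K)\ge nk$. The incidence graph of these cosets and their elements is connected, has $|K|+k$ vertices and $nk$ edges, and contains two distinct cycles. Thus $nk-(|K|+k)+1\ge2$, that is, $|K|-1\le(n-1)k-2$. Since $2/k>1/(2n-1)$,
\[
  \frac{e(K)}{|K|-1}\ge\frac n{n-1-2/k}>\frac n{n-1-1/(2n-1)}=\frac{2n-1}{2n-3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:odd} and~\ref{thm:all}]
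Among the subsets of $K$ with at least two elements, choose $K_0$ maximizing $\rho=e(K_0)/(|K_0|-1)$. Then
\[
  \rho>\frac{2n-1}{2n-3}>\frac n{n-1},
\]
and $e(I)\le\rho(|I|-1)$ for every nonempty $I\subseteq K_0$. If all edges in $K_0$ had the same label, its components would be points, paths and $n$-cycles, giving $\rho\le n/(n-1)$. So $K_0$ contains an edge labelled $a$ and an edge labelled $b$.

Let $F$ be a nonempty finite set. Choose $x\in F$ and $s\in\{a,b\}$ with $sx\notin F$, and a right translate $K_0g$ containing $x$ and $sx$. Then $I=F\cap K_0g$ is a nonempty proper subset of $K_0g$. The larger set $F'=F\cup K_0g$ satisfies
\[
  e(F')-e(F)\ge e(K_0)-e(I)\ge\rho\,(|K_0|-|I|)=\rho\,(|F'|-|F|).
\]
Starting from one point and repeating this construction, we obtain arbitrarily large sets $F$ with $e(F)\ge\rho(|F|-1)$. By \eqref{eq:density},
\[
  h(m,n)\le m-\rho<m-1-\frac1{n-3/2}.\qedhere
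\]
\end{proof}

\subsection{Paradoxical decompositions and random walks}

The \emph{Tarski number} of a group $G$ is the least $k+l$ for which there are pairwise disjoint subsets $P_1,\dots,P_k,Q_1,\dots,Q_l$ and elements $g_i,g_j'$ with $G=\bigcup_ig_iP_i=\bigcup_jg_j'Q_j$.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Put $G=B(m,n)$. Every torsion group has Tarski number at least $6$ \cite{CGH}. To recall the reason, suppose that $k\le2$. After a translation, $G=P_1\cup gP_2$. Counting points in each finite orbit of $\langle g\rangle$ gives $P_1\cup P_2=G$, which leaves no room for the $Q_j$. Hence $k\ge3$, and likewise $l\ge3$.

For the reverse inequality, put $y_i=a^{-i}ba^i$ and
\[
  S_1=\{1,y_0,y_1\},\qquad S_2=\{1,y_2,y_3\}.
\]
We claim that, for all finite $E_1,E_2\subseteq G$, the set $V=S_1E_1\cup S_2E_2$ satisfies
\begin{equation}\label{eq:hall}
  |V|\ge|E_1|+|E_2|.
\end{equation}
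Let $\chi:G\to\Z/n\Z$ be the exponent sum of $a$. Since $\chi(y_i)=0$, we may assume that $E_1$, $E_2$ and $V$ lie in one fibre of $\chi$. Then $F=V\cup aV\cup a^2V\cup a^3V$ is a disjoint union, and it contains at least $3|V|$ edges labelled $a$. For $x\in E_1$ and $i\in\{0,1\}$, and for $x\in E_2$ and $i\in\{2,3\}$, it also contains the edge labelled $b$ from $a^ix$ to $ba^ix=a^iy_ix$. These edges are distinct. As $\varepsilon\le1/4$, we get
\[
  3|V|+2(|E_1|+|E_2|)\le e(F)\le(1+\varepsilon)|F|\le5|V|,
\]
which proves \eqref{eq:hall}.

Hall's marriage theorem now gives an injection $\varphi:G\times\{1,2\}\to G$ with $\varphi(x,j)\in S_jx$. The six sets
\[
  P_{j,s}=\{sx\mid \varphi(x,j)=sx\},\qquad j\in\{1,2\},\ s\in S_j,
\]
are pairwise disjoint, and $G=\bigcup_{s\in S_j}s^{-1}P_{j,s}$ for each $j$. So the Tarski number is $6$.

The lower bound on $\varrho$ is Kesten's \cite{Kesten}. For the upper bound, put $h=h(m,n)$. The Cayley graph is $2m$-regular, and its edge isoperimetric number is $2h$. For an infinite $D$-regular graph with edge isoperimetric number $\iota$, the adjacency operator has norm at most $\sqrt{D^2-\iota^2}$ \cite{Mohar}. Therefore
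\[
  m^2\varrho^2\le m^2-h^2\le m^2-(m-1-\varepsilon)^2\le(1+\varepsilon)(2m-1).\qedhere
\]
\end{proof}

\end{document}
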